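\documentclass[reqno,11pt]{amsart}
\usepackage{amsmath,amssymb,amsthm}
\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{definition}[theorem]{Definition}
\newcommand{\bbP}{\mathbb P}
\newcommand{\bbE}{\mathbb E}
\newcommand{\bbZ}{\mathbb Z}
\newcommand{\bbC}{\mathbb C}
\newcommand{\cA}{\mathcal A}
\newcommand{\cB}{\mathcal B}
\newcommand{\cD}{\mathcal D}
\newcommand{\cE}{\mathcal E}
\newcommand{\cG}{\mathcal G}
\newcommand{\cL}{\mathcal L}
\newcommand{\cP}{\mathcal P}
\newcommand{\gep}{\varepsilon}
\newcommand{\gl}{\lambda}
\newcommand{\tH}{\widetilde H}
\DeclareMathOperator{\dist}{dist}
\DeclareMathOperator{\sign}{sign}

\title[Disappearance of the local integrals of motion]{Strongly disordered quantum spins in dimension two and higher: disappearance of the local integrals of motion}
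\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We study quantum spins on $\bbZ^d$ in independent random fields, with random nearest-neighbor Ising interactions of strength $\gamma$. Many-body localization at strong disorder is the statement that, for small $\gamma$, the spins can be deformed into quasi-local conserved operators. We prove that this picture is false in every dimension $d\geq2$. Whatever decay is prescribed for the tails in operator norm, with probability tending to one as $\gamma\to0$, every conserved operator with such tails is close to a multiple of the identity. We also show that the first time at which a typical spin can be reversed is $\exp(\Theta(\log^2(1/\gamma)))$. The results are uniform in the volume and use no assumption on level statistics or thermalization. They come from rare configurations of the surrounding spins, which tune the reversal of a line of about $\log(1/\gamma)$ spins into resonance.
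\\[4pt]
2020 \textit{Mathematics Subject Classification: 82B44, 82C10, 81Q15.}
\\
Keywords: \textit{Many-body localization, Local integrals of motion, Disordered systems, Resonances, Spectral diffusion.}
\end{abstract}

\maketitle

\section{Introduction}

\subsection{Physical motivations}

Non-interacting spins in random fields never relax, since each of them is conserved. The theory of many-body localization \cite{BAA,GMP} predicts that this survives weak interactions. In its standard form \cite{HNO,SPA}, it says that each spin is dressed into a conserved operator which is, in operator norm, almost supported near the original site. These operators are the \emph{local integrals of motion}, or l-bits. The stronger the disorder, the closer they should be to the bare spins.

The original perturbative arguments apply in any dimension. It was later argued that exact l-bits can only exist in chains \cite{CPLS,DH17}. The rigorous construction of l-bits is also limited to chains, and De Roeck and Imbrie \cite[\S3]{DI} ask whether this is a weakness of the method or a real failure. They give a heuristic argument for the second answer. In this article we prove, for a nearest-neighbor model, that the conclusion of the one-dimensional theorems is false when $d\geq2$.

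\subsection{Definition of the model}

Let $\Lambda\subset\bbZ^d$ be finite, and let $X_x,Z_x$ be the Pauli matrices at the site $x$. Fix $a,b>0$ with $a^2+b^2=1$. The Hamiltonian is
\begin{equation}\label{model}
H=\sum_{x\in\Lambda}h_xZ_x+\gamma\sum_{e=\{x,y\}}J_e\,O_xO_y,\qquad O_x:=aZ_x+bX_x,
\end{equation}
where $e$ runs over the nearest-neighbor edges of $\Lambda$. The fields $h_x$ are uniform on $[-1,1]$, the couplings $J_e$ are uniform on $[1,2]$, and they are all independent. Up to a global rotation, this is the mixed-field Ising model with disorder strength $1/\gamma$. We write $A(t):=e^{itH}Ae^{-itH}$.

Let $B_R:=[-R,R]^d\cap\bbZ^d$, and let $\cA_R$ be the algebra of operators supported in $B_R$. Distances between operators are taken in operator norm. We set
\[
\gl:=\log(1/\gamma),\qquad L:=\lceil\gl^3\rceil .
\]
An event holds \emph{with high probability} if its probability tends to $1$ as $\gamma\to0$, uniformly over all finite $\Lambda\supset B_L$.

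\subsection{Review of the known results}

\subsubsection{Case of dimension one}
Imbrie \cite{Imbrie} constructed l-bits in a mixed-field Ising chain, under an assumption of limited level attraction. His argument was amended and formally verified in \cite{Borgnia}. Under the same kind of assumption, De Roeck, Hannani and Huveneers \cite{DHH} treat weak perturbations of $\sum h_xZ_x$, which is the regime of \eqref{model}. Their l-bits have exponential tails, uniformly in small $\gamma$, outside a random set of sites whose density vanishes with $\gamma$.

Two unconditional results are relevant here. By \cite[Th.~1]{DGHP}, a chain of length $n$ has l-bits with uniformly exponential tails with probability at least $\exp(-\gamma^cn)$. For $d=1$ and $\Lambda=B_L$, this probability tends to one. In chains of any length, approximate l-bits are conserved up to times $\exp(c\gl^{2-\epsilon})$ \cite{DHMP}.

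\subsubsection{Case of higher dimensions}
The avalanche theory \cite{DH17,DI} predicts that a rare region of weak disorder thermalizes the whole system. It relies on a random matrix description of that region and of the spins it absorbs. Numerical studies, on the other hand, find good approximate l-bits in two and three dimensions \cite{CVC,WPS}. We know of no earlier proof that l-bits fail in a model such as \eqref{model}.

The mechanism used below is known in physics. The frequency of a transition depends on the state of the spins around it, and for $d\geq2$ its possible values are expected to fill a continuum \cite{NGH}. The enhancement of resonances by this \emph{spectral diffusion} is studied in \cite{GMPB}.

\subsection{Outline of the results}

From now on $d\geq2$. Our first theorem excludes local integrals of motion, whether or not they belong to a complete set.

\begin{theorem}\label{thm:liom}
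Let $\alpha>0$, and let $f:\mathbb N\to[0,\infty)$ be any function with $f(R)\to0$. With high probability, every operator $\tau$ such that
\[
\|\tau\|\leq1,\qquad[H,\tau]=0,\qquad\dist(\tau,\cA_R)\leq f(R)\ \text{ for all }R
\]
satisfies $\dist(\tau,\bbC\mathbf 1)\leq\alpha$.
\end{theorem}

An l-bit has spectrum $\{-1,1\}$, so it is at distance $1$ from $\bbC\mathbf 1$. The second theorem gives the time scale on which conservation fails.

\begin{theorem}\label{thm:time}
There exists $c>0$ such that, with high probability,
\begin{align}
\sup_{0\leq t\leq\exp(c\gl^2)}\|Z_0(t)-Z_0\|&\leq\gamma^{1/3},\label{short}\\
\sup_{0\leq t\leq\exp(6\gl^2)}\|Z_0(t)-Z_0\|&\geq2-\gamma^{1/3}.\label{long}
\end{align}
In particular, every $\tau$ commuting with $H$, quasi-local or not, satisfies $\|\tau-Z_0\|\geq1-\gamma^{1/3}$.
\end{theorem}

The bound \eqref{short} is a variant of \cite{DHMP}. It shows that the order $\gl^2$ in \eqref{long} is optimal.

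Section \ref{sec:results} states the resonance theorem behind these results and the three estimates it rests on. In Section \ref{sec:comments} we discuss their scope, and deduce Theorem \ref{thm:liom} and \eqref{long}. Section \ref{sec:eff} constructs an effective Hamiltonian and proves \eqref{short}. Its matrix elements are estimated in Section \ref{sec:bounds}, and the resonance is produced in Section \ref{sec:res}. The Appendix contains a normal form lemma.

\section{Main results}\label{sec:results}

\subsection{First notations and the resonance theorem}

Fix $R\geq0$, a site $x_1\in B_R$ and a pattern $\xi\in\{\pm1\}^{B_R}$. Constants $c,C$ may depend on $d,a,b,R$, and $\gamma$ is always taken small enough. We set
\[
k:=\lceil5\gl\rceil,\qquad x_i:=x_1+(i-1)\mathbf e_1,\qquad S:=\{x_1,\dots,x_k\}.
\]
Let $\bar\xi$ be the pattern $\xi$ reversed on $S\cap B_R$. Let $\Pi_\xi$ be the projection on the states with $Z_x=\xi_x$ for all $x\in B_R$.

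\begin{theorem}\label{thm:res}
With high probability, there exist a unit vector $\Psi$ and a time $t\in[0,e^{6\gl^2}]$ such that
\[
\|(1-\Pi_\xi)\Psi\|\leq\gamma^{1/2},\qquad\|(1-\Pi_{\bar\xi})e^{-itH}\Psi\|\leq\gamma^{1/2}.
\]
\end{theorem}

Most of the work takes place in $B:=B_L$. We write $H_B$ for the Hamiltonian of $B$, and $H_0:=\sum_{x\in B}h_xZ_x$. For a configuration $v\in\{\pm1\}^B$ and $A\subset B$, let $v^A$ be $v$ reversed on $A$. The \emph{form} of the transition $v\to v^A$ is the vector $\phi:=v\mathbf 1_A\in\{-1,0,1\}^B$, and $|\phi|:=|A|$. Thus
\[
H_0(v^A)-H_0(v)=-2\phi\cdot h .
\]
Distances between sites are $\ell^1$ distances. The direction $\mathbf e_2$ is called vertical, the \emph{height} of $x$ is $(x-x_1)\cdot\mathbf e_2$, and $y_{i,m}:=x_i+m\mathbf e_2$. We use the parameters
\begin{gather*}
r:=\lceil\gl^{0.3}\rceil,\qquad n_1:=\lceil\gl^{0.5}\rceil,\qquad p:=2\lceil\gl^{0.9}\rceil,\qquad\eta:=\gl^{-1/6},\\
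\delta_1:=e^{-\gl^{0.6}},\qquad\rho:=e^{-\gl^{0.95}},\qquad\delta_2:=e^{-\gl^{1.1}},\qquad\gep:=\gamma^{2k}.
\end{gather*}
Note that $\eta k=o(p)$, $p=o(k)$ and $\rho=\gamma^{o(1)}$.

\subsection{Good environments}

We condition on the signs of the fields $h_x$, $x\notin S$. All estimates are uniform in these signs. Let $v^\circ_x:=-\sign h_x$ be the ground state of $H_0$. We call \emph{free} the sites $y_{i,m}$ with $x_i\in S\setminus B_R$ and $0\leq m\leq k$. Let $\Sigma$ be the set of configurations which are equal to $\xi$ on $B_R$, arbitrary on the free sites, and equal to $v^\circ$ elsewhere. After the conditioning, $\Sigma$ is deterministic.

For $s\in\Sigma$, we write $\bar s:=s^S$ and $\sigma:=s\mathbf 1_S$. Let $h^*$ be obtained from $h$ by changing $h_{x_1}$ so that $\sigma\cdot h^*=0$, and let $u:=h_{x_1}-h^*_{x_1}$. A form $\phi$ is \emph{simple} if
\[
\#\{x\notin S:\phi_x\neq0\}+\#\{i<k:\phi_{x_i}\sigma_{x_i}\neq\phi_{x_{i+1}}\sigma_{x_{i+1}}\}\leq30p .
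\]
Every form with $|\phi|\leq15p$ is simple. Finally, let $w_x:=\log(b^2J_{\{x-\mathbf e_2,x\}}/|h_x|)$ and $\mu:=\bbE[w_x]$.

\begin{definition}\rm
The event $\cG_\sigma$ is defined by three conditions.

(G1) $\dist(2\phi\cdot h^*,\{0,\pm\delta_1\})\geq\rho$ for every simple $\phi\notin\{0,\pm\sigma\}$.

(G2) $|\phi\cdot h^*|\geq\delta_1$ if $1\leq|\phi|\leq n_1$, and $|h^*_x|\geq\gl^{-4d}$ for all $x\in B$.

(G3) $|\sum_{x\in I}(w_x-\mu)|\leq\gl^{2/3}$ for every vertical segment $I\subset B$ with heights in $[1,k]$.
\end{definition}

This event does not depend on $h_{x_1}$, and
\begin{equation}\label{good}
\bbP(\cG_\sigma^c)\leq C\gl^{-2}.
\end{equation}
Indeed, for $\phi\notin\{0,\pm\sigma\}$, $\phi\cdot h^*$ is a non-zero integer combination of the fields, so its density is at most $1$. There are $e^{O(p\log\gl)}$ simple forms, $e^{O(n_1\log\gl)}$ forms with $|\phi|\leq n_1$, and $O(\gl^{3d})$ sites. The $w_x$ are independent with exponential tails, so a given segment violates (G3) with probability at most $2e^{-c\gl^{1/3}}$.

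We also discard a null set, so that $2\phi\cdot h\notin\{0,\pm\delta_1,\pm\delta_2\}$ for all $\phi\neq0$, and the same holds at $h^*$ for $\phi\notin\{0,\pm\sigma\}$.

\subsection{Bounds on the detuning and on the amplitude}

For each $\sigma$, Section \ref{sec:eff} constructs an orthogonal matrix $U$ close to the identity, a diagonal matrix $D_1$ close to $H_0$, and a real symmetric matrix $\tH$, all acting in $B$. On $\cG_\sigma\cap\{|u|\leq\gamma^{1/4}\}$ one has $\tH=UH_BU^*$. The off-diagonal part of $\tH$ only contains transitions which have form $\pm\sigma$, or which change $D_1$ by less than $\delta_2$. The \emph{detuning} and the \emph{amplitude} of the transition $s\to\bar s$ are
\[
\Omega_s:=\langle\bar s|\tH|\bar s\rangle-\langle s|\tH|s\rangle,\qquad T_s:=\langle\bar s|\tH|s\rangle .
\]

\begin{proposition}\label{prop:detuning}
Assume $\cG_\sigma$ and $|u|\leq\gamma^{1/4}$. Let $1\leq i,m\leq k$ and $e=\{y_{i,m-1},y_{i,m}\}$. Then, with all other variables fixed, $\Omega_s$ is a monotone function of $J_e\in[1,2]$. Its slope has absolute value at least $\gamma^{2m}$, and sign
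\[
-\prod_{l=0}^ms_{y_{i,l}}\prod_{l=1}^{m-1}\sign h_{y_{i,l}} .
\]
\end{proposition}

\begin{proposition}\label{prop:amp}
For each $s\in\Sigma$ there is an event $\cB_s$, not depending on $h_{x_1}$, with $\bbP(\cB_s)\leq4/\gl$, such that on $\cG_\sigma\setminus\cB_s$
\[
|\Omega_s|\leq\gep\quad\Longrightarrow\quad|T_s|\geq\gamma^{1.1k}.
\]
\end{proposition}

Let $\cE_s$ be the event that $\cG_\sigma\setminus\cB_s$ holds, that $|\Omega_s|\leq\gep$, and that no other transition competes, in the sense that
\begin{equation}\label{isolated}
|D_1(v^A)-D_1(v)|\geq\delta_2\quad\text{for }v\in\{s,\bar s\},\ 1\leq|A|\leq10k,\ A\neq S .
\end{equation}

\begin{proposition}\label{prop:tune}
With high probability, $\cE_s$ occurs for some $s\in\Sigma$.
\end{proposition}

\section{General comments on the results}\label{sec:comments}

\subsection{Origin of the scales}

Reversing the line $S$ has an amplitude of about $\gamma^k$, so a given configuration is resonant with probability about $\gamma^k$. This cost is exponential in the length of the line, hence sub-exponential in the area $k^2$ of the free region. There are about $2^{k^2}$ configurations to choose from, and the entropy wins once $k$ exceeds a multiple of $\gl$. A chain has no such region, and this is the only place where $d\geq2$ is used.

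The difficulty is that the detunings of different configurations are strongly correlated. Proposition \ref{prop:detuning} is a transversality estimate, which we use as Peres and Solomyak \cite{PS} do for Bernoulli convolutions. The count of resonances is a second moment argument, as in random number partitioning \cite{KKLO} and in resonant delocalization on trees \cite{AW}. The effective Hamiltonian comes from Schrieffer--Wolff transformations, with cutoffs on the denominators as in \cite{DH14} and renormalized energies as in \cite{DGHP,Imbrie}. Those works bound the terms of the expansion from above, whereas we need lower bounds at order $k$.

\subsection{Scope of the results}

In Theorem \ref{thm:liom}, $f$ is arbitrary but is chosen before $\gamma\to0$, as it can be in dimension one. We do not exclude conserved operators whose range diverges as the disorder gets stronger. Moreover, the state $\Psi$ is atypical. Our results concern the operator norm, in which l-bits are defined, and do not prove that typical states thermalize. They are compatible with the approximate l-bits of \cite{CPLS,CVC,WPS}.

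\subsection{From resonances to the absence of integrals of motion}

Theorem \ref{thm:res} with $R=0$ gives \eqref{long}. If $[H,\tau]=0$ then $\|Z_0(t)-Z_0\|\leq2\|\tau-Z_0\|$, which gives the last assertion of Theorem \ref{thm:time}.

\begin{proof}[Proof of Theorem \ref{thm:liom}]
Choose $R_0$ with $f(R_0)\leq\alpha/10$, and then $R>R_0$ with $|B_{R_0}|f(R)\leq\alpha/20$. For $j\in\{R_0,R\}$, take $A_j\in\cA_j$ with $\|\tau-A_j\|\leq f(j)$, and let $A_j^{\rm d}$ be its diagonal part.

By Duhamel's formula, $\|A_j(t)-e^{itH_0}A_je^{-itH_0}\|\leq C\gamma t\|A_j\|$. With high probability all gaps of $\sum_{x\in B_R}h_xZ_x$ exceed $\gamma^{1/4}$. Averaging over $t\in[0,\gamma^{-1/2}]$ and using $\tau(t)=\tau$, we get
\[
\|\tau-A_j^{\rm d}\|\leq f(j)+o(1),
\]
uniformly in $\tau$. With high probability, Theorem \ref{thm:res} applies to all of the finitely many pairs $(x_1,\xi)$. Since $\tau$ has the same expectation in $\Psi$ and in $e^{-itH}\Psi$,
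\[
|A_R^{\rm d}(\xi)-A_R^{\rm d}(\bar\xi)|\leq2f(R)+o(1).
\]
The reversal of a single site $x\in B_R$ is the composition of at most two such moves, started at $x$ and at $x+\mathbf e_1$. Hence the oscillation of $A^{\rm d}_{R_0}$ is at most $2f(R_0)+2f(R)+4|B_{R_0}|f(R)+o(1)$. It follows that $\dist(\tau,\bbC\mathbf 1)\leq3f(R_0)+6|B_{R_0}|f(R)+o(1)\leq\alpha$.
\end{proof}

\section{The effective Hamiltonian, proof of the bound \eqref{short}}\label{sec:eff}

\subsection{A general normal form}

Every matrix can be written $V=\sum_AX_Af_A(Z)$, with $X_A:=\prod_{x\in A}X_x$. The norm $\|V\|_1:=\sum_A\max|f_A|$ is submultiplicative and dominates $\|V\|$.

Let $D$ be real diagonal and let $\Gamma$ be real antisymmetric. Let $\cL$ and $\cP$ be the maps which multiply the entry $(v',v)$ of a matrix by
\[
\Gamma(v',v)\qquad\text{and}\qquad1-\Gamma(v',v)\big(D(v')-D(v)\big),
\]
respectively. We call these numbers \emph{multipliers}. A \emph{bracket} is an iterated commutator, seen as a binary tree, in which at most one of $\cL,\cP$ is applied at each node, leaves included.

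\begin{lemma}\label{lem:nf}
Suppose that the multipliers are bounded by $1/\delta$, where $\delta\leq1$, and that $V$ is real symmetric with $\|V\|_1\leq\delta^2/100$. There is an orthogonal $U$ with $\|U-1\|\leq2\|V\|_1/\delta$ such that, for every $Q$,
\[
U(D+V)U^*=D+\sum_\beta c_\beta\,\beta(V,\dots,V),\qquad UQU^*=Q+\sum_\beta c'_\beta\,\beta(V,\dots,V,Q).
\]
The brackets $\beta$ and their coefficients are universal. In the first sum the root carries $\cP$, and in the second the nodes containing $Q$ carry no multiplier. In each sum, the absolute values of the coefficients of the brackets with $n$ copies of $V$ add up to at most $20^n$. The parts with $n=1$ are $\cP V$ and $[\cL V,Q]$.
\end{lemma}

The proof is in the Appendix. We take $\Gamma(v',v)=g_\delta(D(v')-D(v))$, where
\[
g_\delta(y):=\frac{y}{\max(y^2,\delta^2)},\qquad1-yg_\delta(y)=(1-y^2/\delta^2)_+ .
\]
We call $\delta$ the \emph{cutoff}. If it is smaller than all the gaps of $D$, then $U$ diagonalizes $D+V$.

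\subsection{Construction in two steps}

We write $z_e$ in place of $\gamma J_e$, and allow all real values of the fields and all $|z_e|\leq\gamma^{1/2}$. In both steps we make one exception to the choice above: \emph{we set $\Gamma=0$ for the transitions of form $\pm\sigma$}.

\smallskip
{\bf First step.} We apply Lemma \ref{lem:nf} to $H_B$, with $D=H_0$ and cutoff $\delta_1$, and get a matrix $U_1$. We expand each copy of $V$ into \emph{elementary leaves} $z_eQ_xQ'_y$, with $Q,Q'\in\{aZ,bX\}$. Then $U_1H_BU_1^*-H_0$ is a sum of \emph{terms} of the type $X_Af(Z)$. We call $A$ the \emph{flip set} of the term, and its number of elementary leaves its \emph{order}. We sort the terms into three groups, each of which has a symmetric sum.

\textbullet\ The diagonal terms of order at most $r$ are added to $H_0$. This defines $D_1$.

\textbullet\ The terms with $1\leq|A|\leq n_1$ are dropped. They vanish if (G2) holds and $|u|\leq\gamma^{1/4}$, because their root carries $\cP$.

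\textbullet\ The other terms are called \emph{pieces}, and their sum is $W$.

\smallskip
{\bf Second step.} We apply Lemma \ref{lem:nf} to $D_1+W$, with $D=D_1$ and cutoff $\delta_2$, and get $U_2$. We set
\[
U:=U_2U_1,\qquad\tH:=U_2(D_1+W)U_2^* .
\]
Expanding each copy of $W$ into pieces, $\tH-H_0$ is again a sum of terms $K$, which include those of $D_1-H_0$. By construction,
\begin{equation}\label{vanish}
\langle v'|K|v\rangle=0\quad\text{if }|D_1(v')-D_1(v)|\geq\delta_2\text{ and }v\to v'\text{ does not have form }\pm\sigma .
\end{equation}

Graphs may have multiple edges, and $|G|$ is the number of edges with multiplicity.

\begin{lemma}\label{lem:size}
Both steps are well defined. Each non-zero term $K$ can be given a connected graph $G(K)$, made of the edges of its elementary leaves and of some added lattice edges, with the following properties.

{\rm(i)} Each node, in either step, has a connected subgraph which contains the edges of its own elementary leaves and of no others.

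{\rm(ii)} $K$ involves only the spins and couplings within distance $r$ of $G(K)$.

{\rm(iii)} If $|z_e|\leq\zeta\leq\gamma^{1/2}$ for all $e$, then for $n\geq1$
\begin{equation}\label{size}
\sum_{K:\,|G(K)|\geq n}\|K\|\leq\zeta^{(1-\eta)n}.
\end{equation}
For $z=\gamma J$ this holds with $\zeta=\gamma$, and also with $\|K\|$ replaced by the Lipschitz constant of $K$ in any one variable $h_x$ or $J_e$.

{\rm(iv)} For $z=\gamma J$, one has $\|U-1\|\leq\gamma^{3/4}$, and $UO_xU^*$ is within $\gamma^{n/2}$ of an operator supported within distance $n+r$ of $x$.
\end{lemma}

\begin{proof}
In the first step the multipliers only depend on the flipped spins. So every node is supported on the endpoints of its edges, and these edges are connected unless the node vanishes. In particular, all pieces have order at least $r$, and off-diagonal pieces have order at least $n_1$.

In the second step a multiplier depends on the spins and couplings within distance $r$ of the flip set, which gives (ii). Two nodes commute unless the flip set of one meets the support of the other. A non-zero node without off-diagonal pieces is a single diagonal piece, supported on its graph. In a non-zero commutator involving such a node, the two graphs therefore meet. If both nodes contain off-diagonal pieces, their graphs are within distance $r$, and we join them by at most $r$ added edges. This gives (i). The number of added paths is at most the number of off-diagonal pieces, so a term of order $n$ has $|G(K)|\leq(1+r/n_1)n$.

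We measure a function of $(h,J)$ by its supremum plus its largest Lipschitz constant in one variable. This is submultiplicative, and the multipliers with cutoff $\delta$ have size at most $C\delta^{-2}$. A bracket with $n$ leaves has fewer than $2n$ multipliers. So the terms of order $n$ of the first step have total size at most $(C|B|\delta_1^{-4}\zeta)^n\leq(\delta_1^{-5}\zeta)^n$. In particular $\|W\|_1\leq\zeta^{r/2}\leq\delta_2^2/100$.

A term of order $n$ of the second step has at most $n/r$ pieces, and there are at most $2^n$ ways to share the order among them. The total size of these terms is at most
\[
2^n(\delta_1^{-5}\zeta)^n(C\delta_2^{-4})^{n/r}\leq\big(e^{C\gl^{0.8}}\zeta\big)^n\leq\zeta^{(1-C\gl^{-1/5})n}.
\]
Since $r/n_1=O(\gl^{-1/5})=o(\eta)$, (iii) follows. For (iv) we use the bound on $U-1$ in Lemma \ref{lem:nf}, and repeat the argument for the second sum of that lemma. The operator $O_x$ counts as a leaf whose graph is the vertex $x$.
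\end{proof}

Applying (iv) to the edges which leave $B$, we get
\begin{equation}\label{ext}
UHU^*=UH_BU^*+H_{\rm ext}+O(\gamma^{L/7}),\qquad H_{\rm ext}\text{ supported outside }B_{L/2}.
\end{equation}

\begin{proof}[Proof of \eqref{short}]
We only perform the first step, with cutoff $\gamma^{1/10}$ and without the exception for $\pm\sigma$. As above, $\|U-1\|\leq\gamma^{3/4}$, the terms of order $n$ have total norm at most $\gamma^{n/2}$, and \eqref{ext} holds. A term commutes with $Z_0$ unless it flips the origin. If it does so and has order less than $n$, its forms are supported in a connected set of at most $n$ sites containing $0$. There are at most $C^n$ such forms.

Take $n=\lfloor c_0\gl\rfloor$ with $c_0$ small. With high probability $|2\phi\cdot h|\geq\gamma^{1/10}$ for all these forms, and the corresponding terms vanish. Then $\|[H,U^*Z_0U]\|\leq C\gamma^{n/2}$, so $\|Z_0(t)-Z_0\|\leq4\gamma^{3/4}+Ct\gamma^{n/2}$.
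\end{proof}

\subsection{Thin graphs}

The bound \eqref{size} loses a factor $\gamma^{-\eta k}$ at order $k$, so it does not identify the leading terms. It only allows us to neglect the graphs which have $p$ edges more than necessary. We now show that the remaining graphs meet no small denominator.

\begin{lemma}\label{lem:thin}
Let $G'\subset G$ be connected graphs. Consider a sequence of transitions from $v$ to $v'$. Suppose that one of them, of form $\phi$, flips only vertices of $G'$, and that the others flip only endpoints of edges of $G\setminus G'$.

{\rm(a)} If $v'=v$ and $G$ has two vertices at distance at least $|G|-2p$, then $|\phi|\leq15p$.

{\rm(b)} If $(v,v')=(s,\bar s)$ and $|G|\leq k-1+p$, then $\phi$ is simple.
\end{lemma}

\begin{proof}
The graph $G$ consists of a self-avoiding path and $n$ extra edges. Here $n\leq2p$ in case (a). In case (b), $n\leq p$, since $G$ contains $x_1$ and $x_k$.

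Call a vertex of $G'$ \emph{shared} if it is an endpoint of an edge of $G\setminus G'$. Since $G'$ is connected, its intersection with the path has at most $\max(1,2n)$ components. A shared vertex is an end of such a component or an endpoint of an extra edge. So at most $6n+2$ vertices are shared. A vertex of $G'$ which is not shared is flipped by no other transition. In case (a) it is therefore not flipped at all, and $|\phi|\leq6n+2\leq15p$.

In case (b), $G$ has at most $p$ vertices outside $S$. It has an edge from the hyperplane through $x_i$ orthogonal to $\mathbf e_1$ to the next one, for each $i<k$. Unless this edge is $\{x_i,x_{i+1}\}$, it starts outside $S$. So at most $p$ of the edges $\{x_i,x_{i+1}\}$ are missing from $G$. At a site $x\in S$ which is not shared, $\phi_x\sigma_x$ is $1$ if $x\in G'$ and $0$ otherwise. Hence $\phi\sigma$ can only change across a missing edge or next to a shared vertex. The count defining simple forms is at most $2p+2(6p+2)\leq30p$.
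\end{proof}

Call a matrix element $\langle v'|K|v\rangle$ \emph{thin} if $(v,v',G(K))$ satisfies the hypothesis of (a) or of (b).

\begin{lemma}\label{lem:hol}
Assume {\rm(G1)}. Thin matrix elements extend holomorphically in $(z,u)$ to
\[
\cD:=\{|z_e|\leq\gamma^{1/2}\text{ for all }e,\ |u|\leq\gamma^{1/4}\}.
\]
For given $v,v'$, the extensions satisfy \eqref{size} with $\zeta=\gamma^{1/2}$.
\end{lemma}

\begin{proof}
Expand all commutators into products. By Lemmas \ref{lem:size}(i) and \ref{lem:thin}, every multiplier is evaluated on a transition with a simple form $\phi$. If $\phi\in\{0,\pm\sigma\}$ the multiplier is constant, so assume otherwise.

Since $\gamma^{1/4}=o(\rho)$, (G1) shows that a multiplier of the first step is given on $\cD$ by a single rational expression, bounded by $C/\delta_1$. This applies to all entries of $D_1$, whose terms are thin. So the difference of $D_1$ along the transition is holomorphic, and within $C\gamma^{1/4}$ of $-2\phi\cdot h^*$. Its modulus is at least $\rho/2>\delta_2$. The multipliers of the second step are thus its inverse and $0$. The proof of \eqref{size} only used bounds on the multipliers, and applies unchanged.
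\end{proof}

We use this lemma through Cauchy's estimate. If $F(z)$ is holomorphic and bounded by $M$ for $|z_e|\leq\gamma^{1/2}$, and $F_{\geq n}$ is the part of its Taylor series of degree at least $n$, then
\begin{equation}\label{cauchy}
|F_{\geq n}(\gamma J)|+|\partial_{J_e}F_{\geq n}(\gamma J)|\leq CM(3\gamma^{1/2})^n .
\end{equation}

It remains to identify the Taylor coefficients. We index the monomials $z^G$ by graphs. Since $H_0$ has simple spectrum, $H_B$ has an analytic eigenvalue $H_0(v)+\sum_Gz^GE_G(v)$ near $z=0$.

\begin{lemma}\label{lem:taylor}
Assume {\rm(G1)}, {\rm(G2)} and $|u|\leq\gamma^{1/4}$. Near $z=0$ one has $\tH=H_0+\sum_Gz^G\tH_G$, where $G$ is connected and $\tH_G$ is supported on its vertices. If $G$ has two vertices at distance at least $|G|-2p$, then $\langle v|\tH_G|v\rangle=E_G(v)$.
\end{lemma}

\begin{proof}
All multipliers are analytic near $z=0$, since $2\phi\cdot h\neq\pm\delta_2$. Commutators preserve the stated form of the expansion. So do the multipliers, because the monomials in $D_1(v^A)-D_1(v)$ are connected and meet $A$. This proves the first claim. By \eqref{vanish} and (G1),
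\begin{equation}\label{nosimple}
\text{$\tH_G$ vanishes on the transitions with a simple form $\phi\notin\{0,\pm\sigma\}$.}
\end{equation}

For $z$ very small, we perform a \emph{third step}. We apply Lemma \ref{lem:nf} to $\tH$, with $D=H_0$, a cutoff below all gaps of $H_0$, and no exception. The resulting matrix $U_3$ diagonalizes $\tH=UH_BU^*$. Hence $E_G(v)$ is a sum of $(v,v)$ entries of brackets whose leaves are operators $\tH_{G'}$, where the graphs $G'$ partition $G$. The bracket with one leaf gives $\langle v|\tH_G|v\rangle$. In any other non-zero contribution some leaf is off-diagonal. Its form has $1\leq|\phi|\leq15p$ by Lemma \ref{lem:thin}(a), which \eqref{nosimple} forbids.
\end{proof}

\section{Detuning and amplitude, proof of Propositions \ref{prop:detuning} and \ref{prop:amp}}\label{sec:bounds}

\subsection{The detuning}

{\bf Reduction to a polynomial.} A diagonal term contributes to $\partial_{J_e}\Omega_s$ only if its graph comes within distance $r$ of both $S$ and $y_{i,m}$. Such a graph has two vertices at distance at least $m-2r$. By \eqref{size}, the terms with more than $m+p$ edges contribute $O(\gamma^{m+p/2})$, and they have no Taylor coefficient of degree less than $m+p/2$.

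The other terms are thin. By Lemma \ref{lem:hol}, their contribution to $\Omega_s$ is holomorphic on $\cD$ and bounded by $\gamma^{m/2-o(p)}$. We apply \eqref{cauchy} with $n=m+p/2$, and then Lemma \ref{lem:taylor}. For almost every $J_e$, this gives
\begin{equation}\label{sumG}
J_e\partial_{J_e}\Omega_s=\sum_Gn_e(G)\,z^G\big(E_G(\bar s)-E_G(s)\big)+O(\gamma^{m+p/5}).
\end{equation}
Here $z=\gamma J$, $n_e(G)$ is the multiplicity of $e$, and $G$ runs over the connected graphs which contain $e$, meet $S$, and have $m+n$ edges with $0\leq n<p/2$.

\smallskip
{\bf Removing vertices of degree two.} The coefficients $E_G$ make sense for couplings between arbitrary pairs of sites. Suppose that $x$ has degree two in $G$, and that its neighbors $y,y'$ lie in different components of $G-x$. Let $G'$ be obtained by replacing the two edges at $x$ by one edge $\{y,y'\}$. Then
\begin{equation}\label{series}
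E_G(v)=\frac{b^2v_x}{h_x}\,E_{G'}(v).
\end{equation}
To see this, set the couplings outside $G$ to zero, treat the two components exactly, and expand in the two couplings at $x$. Each component is acted on by only one of them. So the only intermediate state in the mixed second-order term is the one where $x$ alone is flipped, and this term has coefficient $2b^2\langle O_y\rangle\langle O_{y'}\rangle/(2v_xh_x)$. The first-order term in a direct coupling between $y$ and $y'$ has coefficient $\langle O_y\rangle\langle O_{y'}\rangle$. This proves \eqref{series}.

\smallskip
{\bf The leading graph.} For $n=0$ the only graph is the vertical segment from $x_i$ to $y_{i,m}$. A single edge $\{y,y'\}$ has coefficient $a^2v_yv_{y'}$. By \eqref{series}, the segment contributes
\begin{equation}\label{lead}
-2a^2s_{x_i}s_{y_{i,m}}\prod_{l=1}^m\gamma J_{\{y_{i,l-1},y_{i,l}\}}\prod_{l=1}^{m-1}\frac{b^2s_{y_{i,l}}}{h_{y_{i,l}}}
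\end{equation}
to \eqref{sumG}. This has the announced sign. Its modulus is at least $2a^2(\gamma b^2)^m$. By (G3) it is also at least $\rho\gamma^me^{\mu m}$. Here and below, changing $J_e$ alters the sums in (G3) by at most $\log2$.

\smallskip
{\bf The other graphs.} Let $n\geq1$. The graph $G$ has an edge between the heights $l-1$ and $l$ for each $1\leq l\leq m$. Call a height $l\in[1,m-1]$ \emph{plain} if $G$ has exactly one edge down from it, exactly one edge up from it, and no edge inside it. At most $2n$ heights are not plain.

At a plain height, $G$ has a single vertex, to which \eqref{series} applies. These vertices form at most $2n+1$ vertical segments. The graph $G$ is determined by these segments and by at most $3n+1$ other edges, so there are at most $|B|^{Cn}$ graphs.

Removing all these vertices leaves a connected graph $G'$ with at most $3n+1$ edges. By (G1), the gaps of $H_0$ restricted to its vertices are at least $\rho/2$. Lemma \ref{lem:nf}, applied to these spins with cutoff $\rho/2$, gives $|E_{G'}|\leq\rho^{-Cn}$. We attach to each removed vertex the edge below it, and apply (G3) to each segment. We get
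\[
|z^GE_G(v)|\leq\gamma^{m+n}e^{\mu m}\rho^{-Cn}.
\]
Since $n_e(G)\leq n+1$ and $\rho=\gamma^{o(1)}$, the graphs with $n\geq1$ contribute at most $\gamma^{m+1/2}e^{\mu m}$ in total. Both this quantity and the error in \eqref{sumG} are negligible compared with \eqref{lead}. As $\Omega_s$ is Lipschitz in $J_e$, Proposition \ref{prop:detuning} follows.\qed

\subsection{The amplitude}

We fix the fields other than $h_{x_1}$, and assume (G1) and (G2). When these fail, we declare that $\cB_s$ does not occur.

\smallskip
{\bf The leading coefficient.} Let $P$ be the path $x_1,\dots,x_k$. It is the only connected graph containing $S$ with fewer than $k$ edges. Set $\theta(u):=\langle\bar s|\tH_P|s\rangle$. All multipliers of the first two steps are analytic near $(z,u)=(0,0)$, so $\theta$ is continuous at $0$. We claim that
\begin{equation}\label{theta}
|\theta(0)|\geq\gl^{-Ck}.
\end{equation}

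Take $u\neq0$ small, and let $\omega_j:=-2\sum_{i\leq j}s_{x_i}h_{x_i}$. Consider the chain $x_1,\dots,x_j$ alone, with its normalized eigenvectors $\psi_s,\psi_{\bar s}$ issued from $s$ and $\bar s$. The function $\langle\psi_{\bar s}|O_{x_j}|\psi_s\rangle$ vanishes when one of the $j-1$ couplings does. Let $M_j$ be the coefficient of their product, so that $M_1=b$. First-order perturbation theory in the last coupling, applied to each of the two vectors, gives
\[
M_j=2ab\,s_{x_j}\Big(\frac1{\omega_j}-\frac1{\omega_{j-1}}\Big)M_{j-1}=\frac{4ab\,h_{x_j}}{\omega_{j-1}\omega_j}\,M_{j-1}.
\]
At $u=0$ we have $\omega_k=0$, $0<|\omega_j|\leq2k$ for $j<k$, and $|h_{x_j}|\geq\gl^{-4d}$. Hence $\lim_{u\to0}|\omega_kM_k|\geq\gl^{-Ck}$.

On the other hand, $M_k$ is the coefficient of $z^P$ in $\langle\bar s|U_3(UO_{x_k}U^*)U_3^*|s\rangle$, where $U_3$ comes from the third step. We expand it by Lemma \ref{lem:nf}. The only denominators which vanish at $u=0$ are those of form $\pm\sigma$. A node with flip set $S$ must use all the edges of $P$. So the singular brackets have the shape $[\cL\beta,O_{x_k}]$, where $\beta$ uses all of $P$ and takes $s$ to $\bar s$. If $\beta$ has several leaves, it vanishes by Lemma \ref{lem:thin}(b) and \eqref{nosimple}. Only $\beta=\tH_P$ remains, and
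\[
M_k=\frac{2a\,s_{x_k}\theta(u)}{\omega_k}+O(1)\qquad\text{as }u\to0 .
\]
This proves \eqref{theta}.

\smallskip
{\bf Restriction to the resonance surface.} Let $\Omega'(z,u)$ be $-2s_{x_1}u$ plus the contribution to $\Omega_s$ of the terms with at most $p$ edges. By Lemma \ref{lem:hol}, it is holomorphic on $\cD$ and within $\gamma^{1/3}$ of $-2s_{x_1}u$. By Rouch\'e's theorem it has a unique zero $u_*(z)$ in the disk $|u|<\gamma^{1/4}$. This zero is holomorphic in $z$ and real for real $z$, and $u_*(0)=0$.

Let $T'(z,u)$ be the contribution to $T_s$ of the terms with at most $k-1+p$ edges. Every term of $T_s$ has at least $k-1$ edges. So $T'(z,u_*(z))$ is holomorphic, bounded by $\gamma^{k/2-o(p)}$, and equal to $\theta(0)z^P+O(|z|^k)$ near $0$. Let $Q(J)$ be the part of its Taylor series of degree less than $k+p/2$, evaluated at $z=\gamma J$. This real polynomial does not depend on $h_{x_1}$.

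Suppose that $|\Omega_s|\leq\gep$. By \eqref{size}, $\Omega_s$ is monotone in $u$ with slope of modulus at least $1$, and $|\Omega_s-\Omega'|\leq2\gamma^{(1-\eta)p}$. Therefore $|u-u_*(\gamma J)|\leq\gamma^{p/2}$. Again by \eqref{size}, $T_s$ has Lipschitz constant $\gamma^{k-o(p)}$ in $u$, and $|T_s-T'|\leq\gamma^{k+p/2}$. Together with \eqref{cauchy}, this yields
\begin{equation}\label{TQ}
|T_s-Q(J)|\leq\gamma^{k+p/5}.
\end{equation}

\smallskip
{\bf Lower bound on the polynomial.} We use the inequality of Brudnyi and Ganzburg \cite{BG}. If $Q$ is a real polynomial of degree at most $n$, $\mathcal V\subset\mathbb R^N$ is a convex body, and $\mathcal W\subset\mathcal V$ has positive measure, then
\[
\sup_{\mathcal V}|Q|\leq\big(4N|\mathcal V|/|\mathcal W|\big)^n\sup_{\mathcal W}|Q| .
\]
We take $\mathcal V=[1,2]^N$, where $N$ is the number of edges of $B$, and $n=2k$. The polynomial $j\mapsto Q(j,\dots,j)$ has a coefficient equal to $\gamma^{k-1}\theta(0)$. The coefficients of a polynomial of degree $n$ are at most $C^n$ times its maximum on $[1,2]$. So \eqref{theta} gives $\sup_{\mathcal V}|Q|\geq\gamma^k\gl^{-Ck}$.

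Let $\cB_s$ be the event that $|Q(J)|\leq(N\gl)^{-2k}\sup_{\mathcal V}|Q|$. By the inequality, its probability is at most $4/\gl$. Outside it, $|Q(J)|\geq\gamma^k\gl^{-Ck}=\gamma^{k+O(\log\gl)}$, which dominates the error in \eqref{TQ}. Proposition \ref{prop:amp} follows.\qed

\section{The resonance, proof of Proposition \ref{prop:tune} and Theorem \ref{thm:res}}\label{sec:res}

\subsection{Counting resonant configurations}

By \eqref{size}, both $\Omega_s$ and the differences of $D_1$ are of the type $-2\phi\cdot h$ plus a remainder. The remainder and its Lipschitz constant in each field are at most $\gamma^{1/2}$. In particular, $|\Omega_s|\leq\gep$ implies $|u|\leq\gamma^{1/2}$. If $F_1,F_2$ are two such functions with linearly independent forms, then
\begin{equation}\label{wegner}
\bbP(|F_1|\leq\gep_1,\ |F_2|\leq\gep_2)\leq C\gep_1\gep_2 .
\end{equation}
Indeed, choose two fields for which the corresponding minor is non-zero. As a function of these fields, $(F_1,F_2)$ is a small Lipschitz perturbation of an invertible linear map.

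Let $q_n$ be the density at $0$ of a sum of $n$ independent uniform variables on $[-1,1]$. By the local limit theorem, $q_n\sim(3/2\pi n)^{1/2}$. A sum of $n-1$ such variables lies in $[-1,1]$ with probability $2q_n$.

\subsubsection{First moment}
Condition on everything except $h_{x_1}$. The probability that $|\Omega_s|\leq\gep$ is at most $(1+o(1))\gep/2$. It is asymptotic to $\gep/2$ if $|h^*_{x_1}|\leq1-\gamma^{1/2}$, and it is zero if $|h^*_{x_1}|>1+\gamma^{1/2}$. Therefore $\bbP(|\Omega_s|\leq\gep)\sim\gep q_k$.

By \eqref{good} and Proposition \ref{prop:amp}, requiring $\cG_\sigma\setminus\cB_s$ removes at most $C\gep/\gl$ from this probability. By \eqref{wegner}, requiring \eqref{isolated} removes at most $C(|B|+1)^{10k}\gep\delta_2$. Both are $o(\gep q_k)$. Hence, uniformly in $s$,
\begin{equation}\label{first}
\bbP(\cE_s)\sim\gep q_k .
\end{equation}

\subsubsection{Second moment}
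Let $s,s'$ be independent and uniform in $\Sigma$. By \eqref{first} and Chebyshev's inequality, it is enough to show that the average of $\bbP(\cE_s\cap\cE_{s'})$ is at most $(1+o(1))\gep^2q_k^2$. Each height has $k-O(1)$ free sites, and $5\log2>3$. So for $1\leq m\leq k+1$, the probability that $s$ and $s'$ agree at all heights below $m$ is at most $\gamma^{3m}$. There are three cases.

\smallskip
{\bf 1. The configurations differ on $S$.} Let $S_+$ and $S_-$ be the parts of $S$ where they agree and disagree. Both are non-empty, since $x_1\in S_+$. So \eqref{wegner} gives $\bbP(\cE_s\cap\cE_{s'})\leq C\gep^2$. This is enough for the pairs with $||S_+|-k/2|>k^{2/3}$, whose proportion is $o(1/k)$.

For the other pairs, let $Y_\pm:=\sum_{x\in S_\pm}s_xh_x$. Up to the remainders, $(\Omega_s,\Omega_{s'})$ equals $-2(Y_++Y_-,Y_+-Y_-)$. Single out one field in each of $S_\pm$, and condition on the others. The linear map has determinant $\pm8$, so the conditional probability that both detunings lie in $[-\gep,\gep]$ is at most $(1+o(1))\gep^2/8$. It is zero unless both sums, without the two chosen fields, have modulus at most $1+\gamma^{1/3}$. Thus
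\[
\bbP(\cE_s\cap\cE_{s'})\leq(1+o(1))\,\frac{\gep^2}8\,(2q_{|S_+|})(2q_{|S_-|})=(1+o(1))\,\gep^2q_k^2 .
\]

\smallskip
{\bf 2. They first differ at a height $m\geq1$.} Suppose that they differ at $y_{i,m}$, and let $e=\{y_{i,m-1},y_{i,m}\}$. They have the same $\sigma$. Fix all variables except $(u,J_e)$, and take two points $(u_1,j_1)$ and $(u_2,j_2)$ of $\cE_s\cap\cE_{s'}$.

From $(u_1,j_1)$ to $(u_1,j_2)$, the two detunings move in opposite directions, each by at least $\gamma^{2m}|j_1-j_2|$, by Proposition \ref{prop:detuning}. From $(u_1,j_2)$ to $(u_2,j_2)$, they move in the same direction. So one of them changes by at least $\gamma^{2m}|j_1-j_2|$ in total, and $|j_1-j_2|\leq2\gep\gamma^{-2m}$. For each value of $J_e$, the variable $u$ is confined to an interval of length $2\gep$. Hence $\bbP(\cE_s\cap\cE_{s'})\leq2\gep^2\gamma^{-2m}$. These pairs contribute at most $\sum_{m\geq1}2\gep^2\gamma^m=o(\gep^2q_k^2)$.

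\smallskip
{\bf 3. They are equal.} These pairs contribute at most $\gamma^{3k}\gep=o(\gep^2q_k^2)$.

\smallskip
This proves Proposition \ref{prop:tune}.\qed

\subsection{The oscillation in an arbitrary volume}

We assume that $\cE_s$ holds, and set $H':=UHU^*$. By \eqref{ext}, $H'=\tH+H_{\rm ext}+O(\gamma^{L/7})$. To prevent the exterior of $B$ from disturbing the resonance, we build our state on a normalized ground state $\Phi$ of $H'$.

\subsubsection{The ground state near the origin}
Let $a_x$ be the operator which takes the spin at $x$ from $-v_x^\circ$ to $v_x^\circ$, and let $\nu_x:=\|a_x\Phi\|^2$. Since $\Phi$ is a ground state, $\langle\Phi|a_x^*[H',a_x]|\Phi\rangle\geq0$. For $x\in B_{L/2}$, this gives
\[
2|h_x|\nu_x\leq\sum_K\big|\langle\Phi|a_x^*[K,a_x]|\Phi\rangle\big|+O(\gamma^{L/7}).
\]

Let $K$ have flip set $A\neq\emptyset$, and let $v=v^\circ$ on $A$. By (G2), the transition $v\to v^A$ raises $H_0$ by at least $\gl^{-4d}$. So its form is not $\pm\sigma$, and $K|v\rangle=0$ by \eqref{vanish}. It follows that $\|K\Phi\|^2\leq\|K\|^2\sum_{y\in A}\nu_y$, and that $|v^\circ\rangle$ is an eigenvector of $\tH$. For every term, diagonal or not, we thus have
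\[
\big|\langle\Phi|a_x^*[K,a_x]|\Phi\rangle\big|\leq\|K\|\Big(2\nu_x+\Big(\nu_x\sum_{y\in A}\nu_y\Big)^{1/2}\Big).
\]
We use this for the terms with fewer than $10k$ edges which do not commute with $a_x$, and \eqref{size} for the larger terms. We obtain
\[
\nu_x\leq\gamma^{1/2}\max_{|y-x|\leq20k}\nu_y+\gamma^{9k},\qquad x\in B_{L/2}.
\]
Since $k^2=o(L)$, we can iterate this $20k$ times, and get $\nu_x\leq3\gamma^{9k}$ on $B_{L/4}$. So $\Phi$ is within $\gamma^{4k}$ of a vector whose spins in $B_{L/4}$ are exactly $v^\circ$.

\subsubsection{The two-level dynamics}
For $v\in\{s,\bar s\}$, let $X^v$ be the product of the $X_x$ over the sites where $v\neq v^\circ$. These sites lie in $B_{R+k}$. Consider
\[
F:=[\tH,X^s]-\big(\langle s|\tH|s\rangle-\langle v^\circ|\tH|v^\circ\rangle\big)X^s-T_sX^{\bar s}.
\]
The vector $F|v^\circ\rangle$ is the component of $\tH|s\rangle$ orthogonal to $|s\rangle$ and $|\bar s\rangle$. By \eqref{isolated} and \eqref{vanish}, only terms which flip more than $10k$ sites contribute to it. By \eqref{size}, its norm is at most $\gamma^{9k}$. Moreover $\|F\|\leq C|B|$, and by Lemma \ref{lem:size}, $F$ is within $\gamma^{L/5}$ of an operator supported in $B_{L/4}$. Hence $\|F\Phi\|\leq\gamma^{3k}$. The same holds with $s$ and $\bar s$ exchanged.

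Set $\psi:=X^s\Phi$ and $\bar\psi:=X^{\bar s}\Phi$. The operator $H_{\rm ext}$ commutes with $X^s$ and $X^{\bar s}$, and $|\Omega_s|\leq\gep$. So there is a real number $E$ such that
\[
\|(H'-E)\psi-T_s\bar\psi\|\leq2\gep,\qquad\|(H'-E)\bar\psi-T_s\psi\|\leq2\gep .
\]
Duhamel's formula gives
\[
e^{-it(H'-E)}\psi=\cos(T_st)\,\psi-i\sin(T_st)\,\bar\psi+O(\gep t).
\]
We take $t=\pi/(2|T_s|)$. By Proposition \ref{prop:amp}, $t\leq2\gamma^{-1.1k}\leq e^{6\gl^2}$ and $\gep t\leq2\gamma^{0.9k}$. The vectors $\psi$ and $\bar\psi$ are within $\gamma^{4k}$ of the ranges of $\Pi_\xi$ and $\Pi_{\bar\xi}$, and $\|U-1\|\leq\gamma^{3/4}$. So $\Psi:=U^*\psi$ satisfies the conclusion of Theorem \ref{thm:res}. The events $\cE_s$ only depend on the disorder in $B$, which gives the uniformity in $\Lambda$.\qed

\appendix
\section{On the normal form}

\begin{proof}[Proof of Lemma \ref{lem:nf}]
Set $N_0:=0$ and $V_0:=V$. Define $Y_j:=\cL V_j$, $N_{j+1}:=N_j+\cP V_j$, and
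\[
V_{j+1}:=\sum_{n\geq1}\mathrm{ad}_{Y_j}^n\Big(\frac{N_j+V_j}{n!}+\frac{\cP V_j-V_j}{(n+1)!}\Big).
\]
The matrix $Y_j$ is antisymmetric, and $[Y_j,D]=\cP V_j-V_j$. Therefore
\[
e^{Y_j}(D+N_j+V_j)e^{-Y_j}=D+N_{j+1}+V_{j+1}.
\]
By induction, $V_j$ is a combination of brackets with no multiplier at the root, and $N_j$ is a combination of brackets with $\cP$ at the root.

Give the weight $20^{-n}$ to a bracket with $n$ copies of $V$. Let $\mathsf v_j$ and $\mathsf n_j$ be the weighted sums of the absolute values of the coefficients in $V_j$ and $N_j$. Then $\mathsf v_0=1/20$, and
\[
\mathsf n_{j+1}\leq\mathsf n_j+\mathsf v_j,\qquad\mathsf v_{j+1}\leq(e^{\mathsf v_j}-1)(\mathsf n_j+3\mathsf v_j).
\]
By induction, $\mathsf v_j\leq2^{-j}/20$ and $\mathsf n_j\leq1/10$.

A bracket with $n$ leaves has $\|\cdot\|_1$ norm at most $2^{n-1}\delta^{-(2n-1)}\|V\|_1^n\leq20^{1-n}\|V\|_1/\delta$. So $\|V_j\|_1$ and $\|Y_j\|_1$ are at most $2^{-j}\|V\|_1/\delta$, and all series converge absolutely. We take $U:=\lim_je^{Y_j}\cdots e^{Y_0}$. Then $U(D+V)U^*=D+\lim_jN_j$. Expanding the exponentials in $UQU^*$ gives the second sum, whose weighted coefficients add up to at most $\exp(\sum_j\mathsf v_j)-1\leq1$.
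\end{proof}

\end{document}
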